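\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{assumption}{Assumption}

\newcommand{\real}{\mathbb{R}}
\newcommand{\field}{\mathbb{F}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\thetahat}{\widehat{\theta}}
\newcommand{\Abar}{\bar{A}}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\begin{center}
{\bf\LARGE Hardness of variable selection with constant\\[3pt]
sparsity and correlated Gaussian designs}

\vspace*{.2in}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Variable selection is the problem of predicting a response from a small
subset of $d$ available covariates. When $k$ covariates suffice,
exhaustive search succeeds with order $k \log d$ samples under any
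Gaussian design, whereas the known polynomial-time methods need the design
to be well-conditioned. We ask whether an efficient method can avoid this
requirement by selecting more than $k$ variables. Assuming that the clique
problem has no randomized fixed-parameter algorithm, we show that it
cannot. For any $\epsilon > 0$, an estimator that runs in time
$f(k)\, d^{O(1)}$ and selects at most $d^{1-\epsilon}$ variables fails, in
the worst case, to improve on the zero predictor by one percent, even when
the design covariance is known. We derive this result from a general
construction of linear systems, and work out two further consequences. The
linear dependence of greedy least squares on the condition number has the
optimal exponent, and the sparsest solution and nearest codeword problems
cannot be approximated within a factor $d^{1-\epsilon}$.
\end{abstract}

\section{Introduction}

In many regression problems, including those arising in genomics, imaging
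and econometrics, the number of covariates $d$ far exceeds the number of
samples $n$. Accurate prediction remains possible if the response depends
on only $k \ll d$ of the covariates. For Gaussian covariates with an
arbitrary covariance matrix, best subset selection has prediction risk of
order $k \log d / n$, but it examines roughly $d^k$ subsets. Practical
alternatives, such as the Lasso~\cite{Tib96} and greedy
selection~\cite{Nat95,SSZ10}, come with comparable guarantees when the
design satisfies a restricted eigenvalue condition~\cite{BRT09,RWY10}.
These guarantees deteriorate as the covariates become more nearly
collinear.

Our subject is whether this deterioration can be avoided by an efficient
method that is allowed to select extra variables. Natarajan~\cite{Nat95}
proved that finding a smallest adequate subset is NP-hard. For exact linear
systems, Arora et al.~\cite{ABSS97} and Amaldi and Kann~\cite{AK98} ruled
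out approximation within factors of the form $2^{\log^{1-\delta} d}$,
unless NP has quasi-polynomial algorithms. Foster et al.~\cite{FKT15}
obtained the same factor for regression, where the fit need not be exact.
For the related nearest codeword problem, NP-hardness is known for factors
$d^{c/\log\log d}$~\cite{DKRS03}, and has recently been announced for
factors $d^c$ with a small constant $c$~\cite{OAI26}. When $k$ is treated
as a parameter, Bhattacharyya et al.~\cite{BBE21} ruled out every constant
factor. Axiotis and Sviridenko~\cite{AS21} conjectured that the number of
extra variables must grow linearly with the restricted condition number,
and Lin et al.~\cite{LMW26} derived such a bound from a small-set expansion
hypothesis.

Other work has addressed statistical rates. Zhang et al.~\cite{ZWJ14}
constructed fixed designs on which the dependence of the Lasso on the
restricted eigenvalue is unavoidable, among efficient estimators that
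select at most $k$ variables. For Gaussian designs, there are lower bounds
for preconditioned forms of the Lasso~\cite{KKMR21}, lower bounds for
$k$-sparse estimators based on lattice problems~\cite{GVV24}, and
average-case evidence that efficient estimators need roughly $k^2$
samples~\cite{BDT24,KKMR24}. These results leave room for an efficient
method that, whenever $k$ is small, predicts well under every Gaussian
design by selecting $k^{10}$ or $\sqrt{d}$ variables.

This paper excludes all such methods, up to $d^{1-\epsilon}$ selected
variables, under a standard worst-case assumption. Our main result
(Theorem~\ref{ThmMain}) converts a graph into a linear system with the
following dichotomy. If the graph has a clique of a given size, then the
system has a solution whose sparsity depends only on that size. If not,
then the associated quadratic loss obeys a curvature bound on all vectors
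with up to $d^{1-\epsilon}$ non-zero entries. We then apply the theorem to
three problems. Corollary~\ref{CorGauss} concerns regression with Gaussian
design. It shows in particular that any efficient method selecting at most
$n$ variables needs $n > d^{1-\epsilon}$ samples, where order $k \log d$
suffice statistically. Corollary~\ref{CorCond} concerns sparse least
squares, and identifies the optimal exponent of the condition number.
Corollary~\ref{CorExact} gives the optimal exponent for approximating
sparsest solutions and nearest codewords. All three results concern
procedures with sparse output, and we prove no lower bound for dense
estimators.

Section~\ref{SecBackground} describes the three problems, our complexity
assumption, and the matrices used in the construction.
Section~\ref{SecResults} contains the theorem and its corollaries. We prove
them in Section~\ref{SecProofs}, leaving two technical lemmas and a point
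about numerical precision to the appendices, and list some remaining
questions in Section~\ref{SecDiscussion}.

\paragraph{Notation:} We write $[m] = \{1, \ldots, m\}$, $e_j$ for a
standard basis vector, and $\ones$ for an all-ones vector. The number of
non-zero entries of $z$ is $\|z\|_0$, and $z_S$ is obtained from $z$ by
setting the entries outside $S$ to zero. The \emph{tail}
$\sigma_m(z) = \min_{|S| \leq m} \|z - z_S\|_1$ satisfies
$\sigma_m(z) \leq \sigma_m(z') + \|z - z'\|_1$. These quantities are
applied entrywise to matrices and tensors. For a matrix $M$, we let
$\|M\|_{\mathrm{op}}$ be the spectral norm and $\|M\|_{1 \to 1}$ the
operator norm on $\ell_1$. The latter equals the largest $\ell_1$-norm of a
column, and is multiplicative under tensor products.

\section{Background and problem set-up}
\label{SecBackground}

We first describe the problems to which our results apply, and then the
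model of computation and the main tool of the construction.

\subsection{Problems with sparsity constraints}

\begin{example}[Regression with Gaussian design]
We observe $n$ independent copies of the pair
\begin{equation}
\label{EqnModel}
x \sim N(0, \Sigma), \qquad y = \langle x, \theta^* \rangle + \xi,
\end{equation}
where $x \in \real^d$ and the noise $\xi \sim N(0,1)$ is independent of
$x$. The prediction risk of an estimate is
$\mathcal{R}(\thetahat) = (\thetahat - \theta^*)^T \Sigma
(\thetahat - \theta^*)$. Let $\mathbb{M}(k, \gamma, \nu)$ be the class of
models in which $\Sigma$ has rational entries and
\begin{equation*}
\max_j \Sigma_{jj} \leq 1, \qquad \Sigma \succeq \gamma I, \qquad
\|\theta^*\|_0 \leq k, \qquad (\theta^*)^T \Sigma\, \theta^* \leq \nu.
\end{equation*}
The estimate $\thetahat = 0$ has risk at most $\nu$ throughout this class.
\end{example}

\begin{example}[Sparse least squares]
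Given a rational matrix $X$ with $d$ columns and a rational vector $y$, we
seek a sparse $\thetahat$ whose loss $\|X \thetahat - y\|_2^2$ competes
with that of the best $k$-sparse vector. If $X^T X$ has condition number
$\kappa$, then greedy selection achieves excess loss $\delta \|y\|_2^2$
using $O(k \kappa \log(1/\delta))$ variables~\cite{SSZ10}.
\end{example}

\begin{example}[Exact linear systems]
Given a system $M w = b$ in $d$ unknowns over a field $\field$, we seek a
solution with few non-zero entries. Over a finite field, this is the
nearest codeword problem for the code with parity check matrix $M$.
\end{example}

\subsection{Model of computation}

We call a randomized algorithm \emph{efficient} if, given $k$ and an input
of length $L$, it runs in time $f(k) L^c$ for some computable function $f$
and constant $c$. This class includes all polynomial-time algorithms. In
the model~\eqref{EqnModel}, the algorithm receives $\Sigma$ exactly, and
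the observations truncated to any fixed polynomial (in $d$) number of
binary places. Our corollaries rest on the following hypothesis.

\begin{assumption}
\label{AssClique}
There is no computable function $f$, constant $c$ and randomized algorithm
that decides, in time $f(q) N^c$ and with error probability at most $1/3$,
whether a simple graph on $N$ vertices has a clique of size $q$.
\end{assumption}

This is the randomized form of the conjecture
$\mathrm{FPT} \neq \mathrm{W}[1]$~\cite{DF13}, and it follows from the
randomized exponential time hypothesis~\cite{CHKX06}.

\subsection{Sketches from expander graphs}

Let $E$ be a matrix in which every column has exactly $D$ non-zero entries,
all equal to $1/D$, so that $\ones^T E = \ones^T$. For a set $S$ of
columns, let $\Gamma(S)$ be the set of rows in which some column of $S$ is
non-zero. We call $E$ a \emph{sketch of degree $D$ and order $K$} if
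\begin{equation}
\label{EqnExpand}
|\Gamma(S)| \geq \tfrac{3}{4} D |S| \qquad \text{whenever } |S| \leq K.
\end{equation}
Such matrices are familiar from coding theory~\cite{SS96} and from sparse
recovery in $\ell_1$~\cite{BGIKS08}. We use two of their features: they
increase the sparsity of a vector by a factor of at most $D$, and they can
be stably inverted on any fixed set of $K$ columns.

\section{Main results and some consequences}
\label{SecResults}

Section~\ref{SecGeneral} states a result about general linear systems,
which involves no complexity assumption. Section~\ref{SecSpecific} applies
it to the three examples.

\subsection{A result for general linear systems}
\label{SecGeneral}

Our systems are homogeneous, and their first unknown plays a distinguished
role: a solution is of interest only when this coordinate is non-zero.

\begin{theorem}
\label{ThmMain}
For every integer $t \geq 1$, there is an integer $c_t$ and a randomized
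algorithm with the following properties. Its input is an integer $q \geq 2$
and a graph $H$ on $N \geq k := 2^{c_t q}$ vertices. In time polynomial in
$d := N^{t+10}$, it outputs a rational matrix $A$ with $d$ columns and
$\|A\|_{1 \to 1} \leq 1/2$, such that:
\begin{enumerate}
\item[(a)] If $H$ has a $q$-clique, then there is a vector $w^*$ with
\begin{equation*}
A w^* = 0, \qquad w^*_1 = 1, \qquad \|w^*\|_0 \leq k, \qquad
\|w^*\|_2^2 \leq k.
\end{equation*}
\item[(b)] With probability at least $0.9$, we have
$\|A\|_{\mathrm{op}}^2 \leq N^8$ and, if $H$ has no $q$-clique,
\begin{equation}
\label{EqnCurvature}
\|A w\|_2^2 \geq \frac{w_1^2}{k \, \|w\|_0} \qquad
\text{for all $w \in \real^d$ with } 0 < \|w\|_0 < N^t.
\end{equation}
\end{enumerate}
\end{theorem}

The two sparsity levels in the theorem are of very different sizes. The
level $k$ does not depend on the number of vertices, whereas
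$N^t = d^{\,t/(t+10)}$ is nearly the ambient dimension when $t$ is large.
Moreover, the bound~\eqref{EqnCurvature} applies to approximate solutions
with arbitrarily large coefficients. This stability is what allows us to
treat noisy observations and non-singular designs.

\subsection{Results for specific problem classes}
\label{SecSpecific}

We start with the statistical problem. Here the sample size $n$ and the
number of selected variables $s$ are positive integers, and $\gamma$ and
$\nu$ are positive rationals. All four are functions of $d$ that can be
computed in time polynomial in $d$, and $n$ is polynomially bounded.

\begin{corollary}[Regression with Gaussian design]
\label{CorGauss}
Suppose that for some $\epsilon > 0$ and all large $d$,
\begin{equation}
\label{EqnScaling}
s \leq d^{1-\epsilon} \qquad \text{and} \qquad
s \gamma \max\{1, n \nu\} \leq d^{-\epsilon}.
\end{equation}
Under Assumption~\ref{AssClique}, there is no efficient estimator
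$\thetahat$ and computable function $f$ such that, for all $k$, all
$d \geq f(k)$ and all models in $\mathbb{M}(k, \gamma, \nu)$, we have
\begin{equation*}
\|\thetahat\|_0 \leq s \qquad \text{and} \qquad
\mathcal{R}(\thetahat) \leq 0.99\, \nu
\end{equation*}
with probability at least $1/2$.
\end{corollary}

\noindent{\bf Remarks:} Consider first the choice $\nu = 1$,
$\gamma = d^{-2}$ and $s = n = \lfloor d^{1-\epsilon} \rfloor$. Many
procedures select at most $n$ variables, among them forward selection and
the Lasso with arbitrary data-dependent weights (which always has an
$n$-sparse solution). By Corollary~\ref{CorGauss}, no efficient procedure
of this kind predicts non-trivially from $d^{1-\epsilon}$ samples. The
exponent is optimal, since ordinary least squares attains small risk from a
constant multiple of $d$ samples. Taking $\gamma$ to be a smaller inverse
polynomial shows that no polynomial sample size rescues an estimator
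confined to $d^{1-\epsilon}$ variables.

Next consider a small $\epsilon$, with $s = \lfloor d^{\epsilon} \rfloor$
and $\gamma \leq d^{-2\epsilon}$. The corollary then gives a lower bound of
order $d^{-2\epsilon}/(n \gamma)$ on the risk. The Lasso attains risk
$O(k \log d/(n \gamma))$ once $n \gtrsim k \log d/\gamma$
\cite{BRT09,RWY10}. Thus, up to an arbitrarily small power of $d$, an
efficient estimator cannot improve on the factor $1/\gamma$ while selecting
$f(k)\, d^{o(1)}$ variables. This extends the conclusion of Zhang et
al.~\cite{ZWJ14}, who treated fixed designs and $k$-sparse outputs under a
different complexity assumption.

\medskip

Our second consequence concerns the optimization problem, with no
statistical model.

\begin{corollary}[Sparse least squares]
\label{CorCond}
Let $\epsilon \in (0,1)$ and let $f$ be computable. Under
Assumption~\ref{AssClique}, there is no efficient algorithm that, on every
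instance with condition number $\kappa \leq d$, returns with probability at
least $1/2$ a vector satisfying
\begin{equation*}
\|\thetahat\|_0 \leq f(k)\, d^{1-\epsilon} \qquad \text{and} \qquad
\|X \thetahat - y\|_2^2 \leq
\min_{\|\theta\|_0 \leq k} \|X \theta - y\|_2^2 + 0.99\, \|y\|_2^2 .
\end{equation*}
\end{corollary}

\noindent{\bf Remarks:} In particular, the sparsity $O(k \kappa)$ of greedy
selection cannot be replaced by $f(k) \kappa^{1-\epsilon}$. Restricted
condition numbers are no larger than $\kappa$, so the same is true for
them. Hence the barrier conjectured by Axiotis and Sviridenko~\cite{AS21}
follows from Assumption~\ref{AssClique}, with no hypothesis on small-set
expansion.

\medskip

Lastly, in the absence of noise the construction works over other fields.

\begin{corollary}[Exact linear systems]
\label{CorExact}
Let $\epsilon \in (0,1)$, and let $\field$ be the rationals or a fixed
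finite field. Under Assumption~\ref{AssClique}, no efficient algorithm
distinguishes, for $k \leq d^{1-\epsilon}$ and with error probability at
most $1/3$, systems over $\field$ that have a $k$-sparse solution from
systems that have no $d^{1-\epsilon}$-sparse solution.
\end{corollary}

Since any solution has at most $d$ non-zero entries, the exponent is again
optimal.

\section{Proofs}
\label{SecProofs}

The construction has two stages. The first produces a system with a small
polynomial gap in sparsity, and the second enlarges this gap to nearly the
ambient dimension.

\subsection{Proof of Theorem~\ref{ThmMain}}

We need two facts about sketches. The first is the usual probabilistic
construction, and is verified in Appendix~\ref{AppExist}.

\begin{lemma}
\label{LemExist}
Suppose that $p \, (16 D K/m)^{D/4} \leq 1/101$. Form an $m \times p$
matrix by placing the entries $1/D$ of each column on an independent,
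uniformly random set of $D$ rows. Then it is a sketch of order $K$ with
probability at least $0.99$.
\end{lemma}

The second, proved in Appendix~\ref{AppDecode}, is a variant of the
$\ell_1$ isometry property of expanders~\cite{BGIKS08}. It is important for
us that the map in part (a) is linear and is defined on the whole space.

\begin{lemma}
\label{LemDecode}
Let $E$ be a sketch of order $K$ whose degree is a multiple of $8$.
\begin{enumerate}
\item[(a)] For any set $S$ of at most $K$ columns, there is a matrix $G$
with $\|G\|_{1 \to 1} \leq 9$ and $\ones^T G = \ones^T$, such that
$G E z = z$ for all $z$ supported on $S$.
\item[(b)] If $\|z\|_0 \leq K$, then $\sigma_m(z) \leq 4 \, \sigma_m(E z)$
for every $m \geq 0$.
\end{enumerate}
\end{lemma}

Throughout, we fix the degree $D = 8(t+5)$. The first stage is summarized
by the following result, which we prove in Section~\ref{SecBase}.

\begin{proposition}
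\label{PropBase}
Let $H$ have $N \geq q^3$ vertices. Given an $N^2 \times N^3$ sketch $E$ of
degree $D$ and order $N$, one can construct in time polynomial in $N$ a
matrix $A_0$ with $d_0 \leq N^8$ columns and entries in $[-1,1]$. Each
column has $\ell_1$-norm at most $q^2$ and at most $q^2 + 2D$ non-zero
entries, and the following hold.
\begin{enumerate}
\item[(a)] If $H$ has a $q$-clique, then $A_0 u^* = 0$ for some $u^*$ with
$u^*_1 = 1$, $\|u^*\|_0 \leq q^3 D^{q-1}$ and $\|u^*\|_1 \leq q^3$.
\item[(b)] If $H$ has no $q$-clique, then with $C_0 := 3 q^2 9^q$,
\begin{equation}
\label{EqnBase}
|u_1| \leq C_0 \big\{ \|A_0 u\|_1 + \sigma_N(u) \big\} \qquad
\text{for all } u \in \real^{d_0}.
\end{equation}
\end{enumerate}
Only part (b) uses the expansion property~\eqref{EqnExpand}.
\end{proposition}

For the second stage, we compose this system with itself, as in Arora et
al.~\cite{ABSS97}, but we insert a sketch after each round in order to keep
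the dimension from growing. Set $m = N^{t+1}$. Draw $E$, together with a
matrix $F \in \real^{m \times m d_0}$, as in Lemma~\ref{LemExist}. In both
cases, the number of columns is at most $N^{t+9}$, and we ask for an order
equal to $1/N$ times the number of rows. Taking $c_t$ large ensures that
$N \geq q^3$ and $N^{t+9} (16D/N)^{2t+10} \leq 1/101$. Then $E$ and $F$ are
sketches of orders $N$ and $N^t$, with probability at least $0.98$. The
number of non-zero entries in a row of $F$ is binomial with mean at most
$D N^8$. By the Chernoff bound, all row sums of $F$ are therefore at most
$2N^8$, except with probability $m e^{-D N^8/3}$. Let $\mathcal{E}$ be the
event that all of these properties hold, so that
$\mathbb{P}[\mathcal{E}] \geq 0.9$.

The unknowns are a scalar $w_1$ and matrices
$W_1, \ldots, W_t \in \real^{m \times d_0}$. Writing $a_j \in \real^m$ for
the first column of $W_j$, we impose the equations
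\begin{equation}
\label{EqnAmplify}
a_1 = w_1 e_1, \qquad
A_0 W_j^T = 0 \quad (j \leq t), \qquad
a_{j+1} = F \operatorname{vec}(W_j) \quad (j < t).
\end{equation}
There are at most $1 + t N^{t+9} \leq d$ unknowns. We add further ones,
each with an equation setting it to zero, until there are exactly $d$. Let
$\Abar$ be the matrix of the resulting homogeneous system, and set
$A = \Abar/(4q^2)$. Each column of $\Abar$ has $\ell_1$-norm at most
$q^2 + 2$, and at most $q^2 + 3D + 1$ non-zero entries. Hence
$\|A\|_{1 \to 1} \leq 1/2$. On $\mathcal{E}$, each row of $\Abar$ has
$\ell_1$-norm at most $3N^8$. The squared spectral norm is at most the
product of the largest row and column $\ell_1$-norms, so that
$\|A\|_{\mathrm{op}}^2 \leq N^8$.

\paragraph{Proof of part (a):} Set $w_1^* = 1$ and $a_1 = e_1$, and define
recursively $W_j = a_j (u^*)^T$ and $a_{j+1} = F \operatorname{vec}(W_j)$.
Since $u_1^* = 1$, the first column of $W_j$ is indeed $a_j$, and the
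equations~\eqref{EqnAmplify} hold. By induction,
$\|W_j\|_0 \leq (q^3 D^q)^j$ and $\|W_j\|_1 \leq q^{3j}$. Thus both
$\|w^*\|_0$ and $\|w^*\|_2^2 \leq \|w^*\|_1^2$ are at most $2^{c_t q}$ for
a suitable $c_t$.

\paragraph{Proof of part (b):} Suppose that $\mathcal{E}$ holds, that $H$
has no $q$-clique, and that $\|w\|_0 < N^t$. Define
\begin{equation*}
\delta = \|\Abar w\|_1, \qquad
\tau_j = \sigma_{N^{j-1} - 1}(a_j), \qquad
\omega_j = \sigma_{N^j - 1}(W_j).
\end{equation*}
Mark the $N^j - 1$ entries of $W_j$ that are largest in absolute value. At
most $N^{j-1} - 1$ rows contain $N$ or more marked entries. For any other
row $u$, the tail $\sigma_N(u)$ is at most the $\ell_1$-norm of its
unmarked entries. Summing the bound~\eqref{EqnBase} over these other rows
gives
\begin{equation}
\label{EqnStepOne}
\tau_j \leq C_0 (\delta + \omega_j).
\end{equation}
On the other hand, $W_j$ has fewer than $N^t$ non-zero entries. It follows
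that $\omega_t = 0$, and that Lemma~\ref{LemDecode}(b) applies to $F$,
giving
\begin{equation}
\label{EqnStepTwo}
\omega_j \leq 4 \, \sigma_{N^j - 1}\big(F \operatorname{vec}(W_j)\big)
\leq 4 (\tau_{j+1} + \delta) \qquad \text{for } j < t.
\end{equation}
The bounds~\eqref{EqnStepOne} and~\eqref{EqnStepTwo} yield
$\tau_t \leq C_0 \delta$ and $\tau_j \leq C_0 (5 \delta + 4 \tau_{j+1})$,
whence $\tau_1 \leq (9 C_0)^t \delta$. Since
$\tau_1 = \|a_1\|_1 \geq |w_1| - \delta$, we conclude that
\begin{equation*}
|w_1| \leq 2 (9 C_0)^t \delta = 8 q^2 (9 C_0)^t \, \|A w\|_1 .
\end{equation*}
Finally, $Aw$ has at most $(q^2 + 3D + 1) \|w\|_0$ non-zero entries. The
Cauchy--Schwarz inequality now gives the claim~\eqref{EqnCurvature},
provided that $k \geq 64 q^4 (9 C_0)^{2t} (q^2 + 3D + 1)$. This holds for
all $q \geq 2$ once $c_t$ is large enough. \qed

\subsection{Proof of Proposition~\ref{PropBase}}
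\label{SecBase}

Let $V$ be the vertex set. We would like to describe a signed measure on
$V^q$ that is supported on cliques, but we cannot afford $N^q$ unknowns.
Instead, we expose one coordinate at a time, and store the coordinates on
either side of it in repeatedly sketched form. (Repeated sketching of
tensor products has been used for a different purpose by Ahle et
al.~\cite{AKK20}.) The point of the proof is that any sparse solution can
be decoded, by linear maps, into a single measure on $V^q$.

Let $\Lambda = [N^2]$. Index the rows of $E$ by $\Lambda$ and its columns
by $\Lambda \times V$, and let $E'$ be the same matrix with its columns
indexed by $V \times \Lambda$. A \emph{sweep} is a sequence
$T = (T_1, \ldots, T_q)$ of tensors in
$\real^{\Lambda \times V \times \Lambda}$. Its residuals are
\begin{equation*}
\Delta_i(T) := (E \otimes I_\Lambda) T_i - (I_\Lambda \otimes E') T_{i+1}
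\; \in \; \real^{\Lambda \times \Lambda}, \qquad i = 1, \ldots, q-1,
\end{equation*}
and we write $\res(T) = \sum_i \|\Delta_i(T)\|_1$.

The vector $u$ of unknowns consists of a scalar $u_1$, a tensor
$Z \in \real^{\Lambda \times V \times \Lambda}$, and a sweep $T^{abvv'}$
for each pair of positions $1 \leq a < b \leq q$ and each ordered pair
$(v, v')$ of adjacent vertices. In this sweep, the $a$-th tensor is
restricted to entries with middle index $v$, and the $b$-th tensor to
entries with middle index $v'$. Their other entries are fixed at zero and
are not unknowns. We let $A_0$ be the matrix of the homogeneous system
\begin{equation}
\label{EqnBaseSystem}
\ones^T Z = u_1, \qquad
\sum_{(v,v')} T_1^{abvv'} = Z \quad \text{for all } a < b, \qquad
\Delta_i(T^{abvv'}) = 0 \quad \text{for all } i, a, b, v, v'.
\end{equation}
The number of unknowns is at most
$1 + N^5 + \binom{q}{2} N^2 \cdot q N^5 \leq q^3 N^7 \leq N^8$. An entry of
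$Z$ occurs in $1 + \binom{q}{2}$ equations, with coefficients $\pm 1$. An
entry of a sweep occurs in at most $2D$ equations, with coefficients of
total absolute value at most $2$. This gives the stated bounds on the
columns.

\paragraph{Proof of part (a):} Let $(v_1, \ldots, v_q)$ be a clique.
Starting from $\ell_0 = r_q = e_1 \in \real^\Lambda$, define
\begin{equation*}
\ell_i = E (\ell_{i-1} \otimes e_{v_i}), \qquad
r_{i-1} = E' (e_{v_i} \otimes r_i), \qquad
T_i = \ell_{i-1} \otimes e_{v_i} \otimes r_i .
\end{equation*}
Both terms of $\Delta_i(T)$ equal $\ell_i \otimes r_i$, so the residuals
vanish. Each $T_i$ is non-negative, sums to one, and has at most $D^{q-1}$
non-zero entries. Set $u_1^* = 1$, $Z = T_1$ and $T^{a b v_a v_b} = T$ for
all $a < b$, and set all other sweeps to zero. This solves the
system~\eqref{EqnBaseSystem} using one scalar and $1 + q \binom{q}{2}$
non-zero tensors, which gives the bounds on $u^*$.

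\paragraph{Proof of part (b):} Suppose first that $\|u\|_0 \leq N$. As
$(\lambda, v, \lambda')$ ranges over the positions of the non-zero entries
in all tensors of all sweeps, the pairs $(\lambda, v)$ form a set $S$ and
the pairs $(v, \lambda')$ form a set $S'$, each of size at most $N$. Let
$G$ and $G'$ be the matrices provided by Lemma~\ref{LemDecode}(a) for
$(E, S)$ and $(E', S')$. Every tensor $T_i$ of every sweep in $u$ then
satisfies
\begin{equation}
\label{EqnInvert}
(G E \otimes I_\Lambda) T_i = T_i = (I_\Lambda \otimes G' E') T_i .
\end{equation}
Define linear maps $L_i, R_i : \real^\Lambda \to \real^{V^i}$ by
$L_0 = R_0 = \ones^T$ and
\begin{equation*}
L_i = (L_{i-1} \otimes I_V) \, G, \qquad
R_i = (I_V \otimes R_{i-1}) \, G'.
\end{equation*}
These maps preserve the sum of the entries, and have $\ell_1$-operator norm
at most $9^i$. Now set
\begin{equation*}
\Psi_i := L_{i-1} \otimes I_V \otimes R_{q-i} \; : \;
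\real^{\Lambda \times V \times \Lambda} \to \real^{V^q}.
\end{equation*}
For any sweep $T$ in $u$, the identities~\eqref{EqnInvert} imply that
\begin{equation*}
(L_i \otimes R_{q-i}) (E \otimes I_\Lambda) T_i = \Psi_i T_i, \qquad
(L_i \otimes R_{q-i}) (I_\Lambda \otimes E') T_{i+1} = \Psi_{i+1} T_{i+1}.
\end{equation*}
Subtracting, we find that
$\Psi_i T_i - \Psi_{i+1} T_{i+1} = (L_i \otimes R_{q-i}) \Delta_i(T)$, and
hence
\begin{equation}
\label{EqnTelescope}
\|\Psi_1 T_1 - \Psi_i T_i\|_1 \leq 9^q \res(T) \qquad
\text{for all } i \in [q].
\end{equation}

Take $T = T^{abvv'}$. Because $\Psi_a$ acts as the identity on the middle
factor, $\Psi_a T_a$ is supported on tuples whose $a$-th coordinate is $v$.
Likewise, $\Psi_b T_b$ is supported on tuples whose $b$-th coordinate is
$v'$. Let $B_{ab} \subseteq V^q$ be the set of tuples whose $a$-th and
$b$-th coordinates are not adjacent. At each tuple in $B_{ab}$, at least
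one of $\Psi_a T_a$ and $\Psi_b T_b$ vanishes, so that the
bound~\eqref{EqnTelescope} gives
$\|(\Psi_1 T_1)_{B_{ab}}\|_1 \leq 2 \cdot 9^q \res(T)$. The same map
$\Psi_1$ is used for all sweeps. Therefore the vector $\mu := \Psi_1 Z$
satisfies
\begin{equation}
\label{EqnBadMass}
\|\mu_{B_{ab}}\|_1 \leq
9^q \Big\| Z - \sum_{(v,v')} T_1^{abvv'} \Big\|_1
+ 2 \cdot 9^q \sum_{(v,v')} \res(T^{abvv'}).
\end{equation}
Since $H$ has no $q$-clique, the sets $B_{ab}$ cover $V^q$, and so
$|\ones^T Z| = |\ones^T \mu| \leq \sum_{a<b} \|\mu_{B_{ab}}\|_1$. Different
pairs $(a,b)$ involve disjoint sets of equations. Summing the
bound~\eqref{EqnBadMass} and adding the residual $|u_1 - \ones^T Z|$, we
obtain
\begin{equation}
\label{EqnBaseSparse}
|u_1| \leq 2 \cdot 9^q \, \|A_0 u\|_1 \qquad
\text{whenever } \|u\|_0 \leq N.
\end{equation}

For general $u$, choose $u'$ with $\|u'\|_0 \leq N$ and
$\|u - u'\|_1 = \sigma_N(u)$. Then $|u_1| \leq |u_1'| + \sigma_N(u)$ and
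$\|A_0 u'\|_1 \leq \|A_0 u\|_1 + q^2 \sigma_N(u)$. Applying the
bound~\eqref{EqnBaseSparse} to $u'$ proves the claim~\eqref{EqnBase}. \qed

\subsection{Proof of Corollary~\ref{CorGauss}}
\label{SecProofGauss}

The three corollaries follow a common plan. Fix an integer
$t > 10/\epsilon$, so that $d^{1-\epsilon} = N^{t - c}$ for some $c > 0$.
Given an instance $(H, q)$ of the clique problem, we may add isolated
vertices until $N$ exceeds any prescribed computable function of $q$. We
apply Theorem~\ref{ThmMain}, run the supposed algorithm (stopping it at its
time bound), and test its output. Since $k$ depends only on $q$, the total
time is $g(q) N^{O(1)}$ for a computable $g$. If the acceptance
probabilities with and without a clique are separated by a constant, then
independent repetitions yield an algorithm that contradicts
Assumption~\ref{AssClique}.

Suppose now that the estimator $\thetahat$ exists. Take $N$ so large that
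the conditions~\eqref{EqnScaling} hold, $d \geq f(k)$, and
$d^\epsilon \geq 10^6 k^2$. Set $\eta = 1/(1000 k s)$, choose a rational
$\beta > 0$ with $0.995 \nu \leq \eta \beta^2 \leq 0.996 \nu$, and define
\begin{equation*}
\Sigma = A^T A + \eta \, e_1 e_1^T + \gamma I .
\end{equation*}
Then $\Sigma \succeq \gamma I$ and
$\Sigma_{jj} \leq 1/4 + \eta + \gamma \leq 1$. We give the estimator the
matrix $\Sigma$ and $n$ independent copies of the pair
\begin{equation}
\label{EqnSimulate}
x = A^T g + \sqrt{\eta} \, \zeta e_1 + \sqrt{\gamma} \, h, \qquad
\widetilde{y} = \beta \sqrt{\eta} \, \zeta + \xi,
\end{equation}
where the vectors $g, h$ and the scalars $\zeta, \xi$ are independent and
standard Gaussian. As shown in Appendix~\ref{AppPrecision}, the truncated
samples can be generated in polynomial time, up to total variation distance
$0.01$. We accept if $\|\thetahat\|_0 \leq s$ and
\begin{equation*}
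Q(\thetahat) := \|A \thetahat\|_2^2 + \eta (\thetahat_1 - \beta)^2
\; \leq \; 0.99 \, \nu .
\end{equation*}

Assume that $H$ has a $q$-clique, and let $\theta^* = \beta w^*$. We have
\begin{equation*}
(\theta^*)^T \Sigma \, \theta^* = \beta^2 \big(\eta + \gamma \|w^*\|_2^2\big)
\leq 0.996 \, \nu \, (1 + 1000 k^2 s \gamma) \leq \nu,
\end{equation*}
so that this model lies in $\mathbb{M}(k, \gamma, \nu)$. Its response is
$y = \langle x, \theta^* \rangle + \xi
= \widetilde{y} + \beta \sqrt{\gamma} \, \langle h, w^* \rangle$.
Conditioning on $(g, h, \zeta)$, we see that the Kullback--Leibler
divergence between $n$ copies of $(x, y)$ and $n$ copies of
$(x, \widetilde{y})$ is at most
\begin{equation*}
\frac{n}{2} \beta^2 \gamma \|w^*\|_2^2 \leq 500 \, k^2 s \gamma n \nu
\leq 5 \cdot 10^{-4}.
\end{equation*}
By Pinsker's inequality, their total variation distance is at most $0.02$.
Since $A \theta^* = 0$ and $\theta^*_1 = \beta$, we also have
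$Q(\thetahat) \leq \mathcal{R}(\thetahat)$. We therefore accept with
probability at least $0.47$.

Assume instead that $H$ has no $q$-clique. When the
bound~\eqref{EqnCurvature} holds, every $s$-sparse vector $\theta$
satisfies
\begin{equation*}
Q(\theta) \geq \eta \big\{ 1000 \, \theta_1^2 + (\theta_1 - \beta)^2 \big\}
\geq \frac{1000}{1001} \, \eta \beta^2 > 0.99 \, \nu .
\end{equation*}
In this case, we accept with probability at most $0.1$. \qed

\subsection{Proof of Corollary~\ref{CorCond}}

Take $N$ so large that $f(k) d^{1-\epsilon} < N^t$ and
$N^2 \geq 2 \cdot 10^7 k^3$. With
$\alpha = 1/\lceil \sqrt{1000 k N^t} \, \rceil$ and $\rho = \alpha/(40k)$,
define
\begin{equation*}
X = \begin{bmatrix} A \\ \alpha e_1^T \\ \rho I \end{bmatrix}, \qquad
y = \begin{bmatrix} 0 \\ \alpha \\ 0 \end{bmatrix}.
\end{equation*}
We accept if the output satisfies $\|\thetahat\|_0 < N^t$ and
$\|X \thetahat - y\|_2^2 \leq 0.995 \, \alpha^2$. On the event in
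Theorem~\ref{ThmMain}(b), the condition number obeys
$\kappa \leq (N^8 + 2)/\rho^2 \leq 2 \cdot 10^7 k^3 N^{t+8} \leq d$.

If $H$ has a $q$-clique, then $w^*$ has loss at most
$\rho^2 k \leq \alpha^2/1600$. Since $\|y\|_2^2 = \alpha^2$, we accept with
probability at least $0.45$. If $H$ has no $q$-clique, then by the
bound~\eqref{EqnCurvature}, every $\theta$ with $\|\theta\|_0 < N^t$ has
loss at least
$\alpha^2 \{1000 \, \theta_1^2 + (\theta_1 - 1)^2\} \geq 0.999 \, \alpha^2$.
We then accept with probability at most $0.1$. \qed

\subsection{Proof of Corollary~\ref{CorExact}}

We read the systems~\eqref{EqnAmplify} and~\eqref{EqnBaseSystem} over
$\field$, and append the equation $w_1 = 1$. If $D$ vanishes in $\field$,
we use degree $D+1$ instead. After enlarging $c_t$, this affects neither
the application of Lemma~\ref{LemExist} nor the $k$-sparse solution built
from a clique. It remains to show that if $E$ and $F$
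satisfy~\eqref{EqnExpand} and $H$ has no $q$-clique, then every solution
has at least $N^t$ non-zero entries.

If $|S|$ is at most the order of a sketch, then at least
$2|\Gamma(S)| - D|S| \geq D|S|/2$ rows meet exactly one column of $S$. Over
any field, the sketch therefore does not decrease the number of non-zero
entries of a vector supported on $S$. In particular, $E$ has a left inverse
$G_0$ on such vectors. The matrix
$G = G_0 + e_1 (\ones^T - \ones^T G_0)$ is another left inverse, and it
satisfies $\ones^T G = \ones^T$.

Now let $A_0 u = 0$ with $\|u\|_0 \leq N$, and define $\Psi_i$ as in
Section~\ref{SecBase}. All residuals vanish, so $\Psi_1 T_1 = \Psi_i T_i$
for every sweep. Hence $\mu = \Psi_1 Z$ vanishes on every set $B_{ab}$, and
$u_1 = \ones^T \mu = 0$. Consequently, a solution of the
system~\eqref{EqnAmplify} with $w_1 = 1$ and $\|w\|_0 < N^t$ would satisfy
\begin{equation*}
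\|a_1\|_0 = 1, \qquad \|W_j\|_0 \geq N \|a_j\|_0, \qquad
\|a_{j+1}\|_0 \geq \|W_j\|_0 .
\end{equation*}
These inequalities give $\|W_t\|_0 \geq N^t$, a contradiction. A
distinguishing algorithm would thus accept with probability at least $2/3$
when there is a clique, and at most $1/3 + 0.1$ when there is none. \qed

\section{Discussion}
\label{SecDiscussion}

We have shown that selecting extra variables does not make ill-conditioned
sparse regression tractable, unless the number selected is $d^{1-o(1)}$.
The obstruction is already present when the true sparsity grows arbitrarily
slowly and the design is Gaussian with known covariance. The same
construction determines the optimal exponents for sparse least squares in
terms of the condition number, and for the sparsest solution and nearest
codeword problems in terms of the dimension.

Two questions remain. First, Assumption~\ref{AssClique} is stronger than
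$\mathrm{NP} \not\subseteq \mathrm{BPP}$. We need it because each sketch
multiplies the sparsity by $D$, so that $k$ is exponential in the clique
size; a construction with polynomial growth would yield NP-hardness.
Second, our argument does not apply to dense estimators. Indeed, on the
instances of Section~\ref{SecProofGauss}, a good dense predictor can be
found by solving a linear system. Whether some efficient dense estimator
attains the risk of best subset selection for every Gaussian design is
still open.

\appendix

\section{Proof of Lemma~\ref{LemExist}}
\label{AppExist}

Fix a set $S$ of $j \leq K$ columns, and reveal their $Dj$ rows one at a
time. Given the earlier choices, each choice repeats a previous row with
probability at most $DK/m$, which is less than one by hypothesis. If $S$
violates the bound~\eqref{EqnExpand}, then more than $Dj/4$ choices are
repeats. This event has probability at most $2^{Dj} (DK/m)^{Dj/4}$. Summing
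over the at most $p^j$ sets of each size, the total failure probability is
at most
\begin{equation*}
\sum_{j \geq 1} \big[ p \, (16 D K/m)^{D/4} \big]^j
\leq \sum_{j \geq 1} 101^{-j} = 0.01 .
\end{equation*}

\section{Proof of Lemma~\ref{LemDecode}}
\label{AppDecode}

Both parts follow from one claim. \emph{For any set $S$ of at most $K$
columns and any set $B$ of rows, there is a subset $S_1 \subseteq S$ with
$|S_1| \leq |B|$, and a matrix $G_0$ with $\|G_0\|_{1 \to 1} \leq 4$ whose
columns indexed by $B$ vanish, such that}
\begin{equation}
\label{EqnPartial}
G_0 E z = z_{S \setminus S_1} \qquad
\text{for all $z$ supported on $S$.}
\end{equation}

To prove it, let $S_1$ be maximal under inclusion among the subsets
$U \subseteq S$ with $|\Gamma(U) \setminus B| \leq \frac{5}{8} D |U|$. The
empty set is one such subset. By expansion,
$\frac{3}{4} D |S_1| \leq \frac{5}{8} D |S_1| + |B|$, so that
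$|S_1| \leq 8|B|/D \leq |B|$. Put $S_2 = S \setminus S_1$ and
$B_1 = B \cup \Gamma(S_1)$. Maximality implies that
$|\Gamma(U) \setminus B_1| \geq \frac{5}{8} D |U|$ for every
$U \subseteq S_2$. By Hall's theorem, there are disjoint sets
$P_j \subseteq \Gamma(\{j\}) \setminus B_1$ for $j \in S_2$, each of size
$5D/8$.

Define a linear map $P$ into $\real^{S_2}$ by
$(P x)_j = \sum_{i \in P_j} x_i$. It has $\ell_1$-operator norm at most
one, and it ignores the coordinates in $B_1$. Hence the columns of $PE$
indexed by $S_1$ vanish. The columns indexed by $S_2$ form a square matrix
$M$ with diagonal entries $5/8$, whose off-diagonal entries are
non-negative and sum to at most $3/8$ in each column. It follows that
$\|M x\|_1 \geq \|x\|_1/4$ for all $x$. The matrix $G_0 = M^{-1} P$,
extended by zero rows outside $S_2$, has the claimed properties.

For part (a), take $B = \emptyset$, so that $S_1 = \emptyset$, and set
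$G = G_0 + e_1 (\ones^T - \ones^T G_0)$. Then $\ones^T G = \ones^T$ and
$\|G\|_{1 \to 1} \leq 4 + 1 + 4$. For $z$ supported on $S$, we have
$\ones^T E z = \ones^T z = \ones^T G_0 E z$, and so $G E z = z$.

For part (b), let $S$ be the support of $z$, and let $B$ index the $m$
entries of $Ez$ that are largest in absolute value. By the
identity~\eqref{EqnPartial},
\begin{equation*}
\sigma_m(z) \leq \|z_{S \setminus S_1}\|_1
= \big\| G_0 \big(Ez - (Ez)_B\big) \big\|_1 \leq 4 \, \sigma_m(Ez).
\end{equation*}

\section{Technical details for Corollary~\ref{CorGauss}}
\label{AppPrecision}

Suppose that the estimator reads $b$ binary places of each observation. In
time polynomial in $d$ and $b'$, we can generate rational approximations
that are coupled to the $n(d+1)$ variables in~\eqref{EqnSimulate}, and are
all within $2^{-b'}$ of them with probability at least $0.995$. Each of
these variables is Gaussian with variance at least $\gamma$. Since its
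density is unimodal and bounded by $\gamma^{-1/2}$, it lies within
$2^{-b'}$ of a multiple of $2^{-b}$ with probability
$O\big(2^{-b'} (2^b + \gamma^{-1/2})\big)$. A value of $b'$ polynomial in
$d$ therefore ensures that all of the truncations agree with probability at
least $0.99$.

\begin{thebibliography}{99}
\small

\bibitem{AKK20} T.~D. Ahle, M.~Kapralov, J.~B.~T. Knudsen, R.~Pagh,
A.~Velingker, D.~P. Woodruff and A.~Zandieh. Oblivious sketching of
high-degree polynomial kernels. In \emph{SODA}, 2020.

\bibitem{AK98} E.~Amaldi and V.~Kann. On the approximability of minimizing
nonzero variables or unsatisfied relations in linear systems.
\emph{Theoretical Computer Science}, 209, 1998.

\bibitem{ABSS97} S.~Arora, L.~Babai, J.~Stern and Z.~Sweedyk. The hardness
of approximate optima in lattices, codes, and systems of linear equations.
\emph{Journal of Computer and System Sciences}, 54, 1997.

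\bibitem{AS21} K.~Axiotis and M.~Sviridenko. Sparse convex optimization via
adaptively regularized hard thresholding. \emph{Journal of Machine Learning
Research}, 22, 2021.

\bibitem{BBGIKS08} R.~Berinde, A.~C. Gilbert, P.~Indyk, H.~Karloff and M.~J. Strauss.
Combining geometry and combinatorics: a unified approach to sparse signal
recovery. In \emph{Allerton Conference}, 2008.

\bibitem{BBE21} A.~Bhattacharyya, \'E.~Bonnet, L.~Egri, S.~Ghoshal, Karthik
C.~S., B.~Lin, P.~Manurangsi and D.~Marx. Parameterized intractability of
even set and shortest vector problem. \emph{Journal of the ACM}, 68, 2021.

\bibitem{BRT09} P.~J. Bickel, Y.~Ritov and A.~B. Tsybakov. Simultaneous
analysis of Lasso and Dantzig selector. \emph{Annals of Statistics}, 37,
2009.

\bibitem{BDT24} R.-D. Buhai, J.~Ding and S.~Tiegel.
Computational-statistical gaps for improper learning in sparse linear
regression. In \emph{COLT}, 2024.

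\bibitem{CHKX06} J.~Chen, X.~Huang, I.~A. Kanj and G.~Xia. Strong
computational lower bounds via parameterized complexity. \emph{Journal of
Computer and System Sciences}, 72, 2006.

\bibitem{DKRS03} I.~Dinur, G.~Kindler, R.~Raz and S.~Safra. Approximating
CVP to within almost-polynomial factors is NP-hard. \emph{Combinatorica},
23, 2003.

\bibitem{DF13} R.~G. Downey and M.~R. Fellows. \emph{Fundamentals of
Parameterized Complexity}. Springer, 2013.

\bibitem{FKT15} D.~Foster, H.~Karloff and J.~Thaler. Variable selection is
hard. In \emph{COLT}, 2015.

\bibitem{GVV24} A.~Gupte, N.~Vafa and V.~Vaikuntanathan. Sparse linear
regression and lattice problems. In \emph{TCC}, 2024.

\bibitem{KKMR21} J.~Kelner, F.~Koehler, R.~Meka and D.~Rohatgi. On the
power of preconditioning in sparse linear regression. In \emph{FOCS}, 2021.

\bibitem{KKMR24} J.~Kelner, F.~Koehler, R.~Meka and D.~Rohatgi. Lasso with
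latents: efficient estimation, covariate rescaling, and
computational-statistical gaps. In \emph{COLT}, 2024.

\bibitem{LMW26} H.~Lin, V.~Mirrokni and D.~P. Woodruff. The
condition-number barrier in sparse least squares. Preprint, 2026.

\bibitem{Nat95} B.~K. Natarajan. Sparse approximate solutions to linear
systems. \emph{SIAM Journal on Computing}, 24, 1995.

\bibitem{OAI26} OpenAI. Ten advances in mathematics and theoretical
computer science (chapter on the closest vector problem). Manuscript, 2026.

\bibitem{RWY10} G.~Raskutti, M.~J. Wainwright and B.~Yu. Restricted
eigenvalue properties for correlated Gaussian designs. \emph{Journal of
Machine Learning Research}, 11, 2010.

\bibitem{SSZ10} S.~Shalev-Shwartz, N.~Srebro and T.~Zhang. Trading accuracy
for sparsity in optimization problems with sparsity constraints. \emph{SIAM
Journal on Optimization}, 20, 2010.

\bibitem{SS96} M.~Sipser and D.~A. Spielman. Expander codes. \emph{IEEE
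Transactions on Information Theory}, 42, 1996.

\bibitem{Tib96} R.~Tibshirani. Regression shrinkage and selection via the
Lasso. \emph{Journal of the Royal Statistical Society, Series B}, 58, 1996.

\bibitem{ZWJ14} Y.~Zhang, M.~J. Wainwright and M.~I. Jordan. Lower bounds
on the performance of polynomial-time algorithms for sparse linear
regression. In \emph{COLT}, 2014.

\end{thebibliography}

\end{document}
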